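\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\prob}{\mathbf P}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\cov}{\mathbf{Cov}}
\newcommand{\vr}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ngl}{O(N^{-\infty})}
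\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\tr}{tr}

\title[Membranes with convex bending energy]{The scaling limit of membranes\\ with convex bending energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
On $\Z^d$, $d\ge2$, we consider random fields whose energy is an even convex function of the discrete derivatives of order $k$, the main example being a membrane with bending energy $\sum_xV(\nabla^2\vr_x)$. We assume no smoothness, no strict convexity and no upper bound on the growth. Hard constraints and vector-valued fields are allowed. We prove that, with clamped boundary conditions on a Lipschitz domain, the rescaled field converges to a Gaussian field whose covariance is the Green's function of an elliptic operator of order $2k$ with constant coefficients. The convergence is uniform when $d<2k$, which gives the limit of the maximum. When $d\ge2k$ it holds in every Sobolev space of order below $k-d/2$.
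\end{abstract}
\maketitle

\section{Introduction}

A membrane is a random surface which pays for being bent rather than for being stretched. On the lattice it is described by heights $\vr=(\vr_x)_{x\in\Z^d}$ which vanish outside a finite set $\Lambda$ and have the law
\begin{equation}\label{eq:law}
\prob_\Lambda(\mathrm d\vr)=\frac1{Z_\Lambda}\,\mathrm e^{-H(\vr)}\prod_{x\in\Lambda}\mathrm d\vr_x .
\end{equation}
The Gaussian membrane model has $H=\frac12\sum_x|\Delta\vr_x|^2$. After a summation by parts this is $\frac12\sum_x\sum_{i,j}|\nabla_i\nabla_j\vr_x|^2$, a quadratic function of the discrete Hessian. \citet{CDH19} showed that in $d\ge2$ it rescales to the Gaussian field associated with the clamped bilaplacian. They left two questions. The first, on the maximum in $d=4$, was answered by \citet{Sch20}. The second asks for the scaling limit when $H=\sum_xV_1(\nabla\vr_x)+\sum_xV_2(\Delta\vr_x)$ with $V_1,V_2$ convex. Behind it lies the problem of universality: is the nature of the limit determined just by the order of the derivatives which the energy penalises?

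For membranes little is known about this problem. In $d=1$ the field is an integrated random walk, and \citet{CD09} treat general potentials. In $d\ge2$, \citet{CDH21} treat quadratic $V_1$ and $V_2$. \citet{Tho23} obtained the scaling limit for $H=\sum_xV_2(\Delta\vr_x)$ when $V_2$ is even and uniformly convex with bounded second and third derivatives. In that model the variables $\Delta\vr_x$ are asymptotically independent, and the stiffness of the limit is explicit. The entries of the Hessian, in contrast, satisfy compatibility relations at every site, and the stiffness has to come from homogenisation.

Much more is known for gradient models. For potentials with $0<c\le V''\le C$ the limit is a Gaussian free field \citep{NS97,GOS01,Mil11}. This was extended to mixtures of uniformly convex models by \citet{BS11} and \citet{BCS26}, to the continuous solid-on-solid model by \citet{AW23}, and to uniform real Lipschitz functions on the triangular lattice by \citet{OAI26}. Variance bounds for degenerate convex potentials are due to \citet{MP22} and \citet{Dar23}. These works concern scalar fields with pair interactions, for which the representation of \citet{HS94} involves a random walk. For higher derivatives or vector-valued fields there is in general no random walk, no maximum principle and no FKG inequality. Vector-valued gradient models at low temperature were treated by renormalisation in \citet{ABKM19}.

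In this article we prove universality for even convex energies of any order $k$ (Theorem~\ref{thm:main}). The main cases are the following.
\begin{itemize}[label=$\spadesuit$,leftmargin=*]
\item Let $V$ be any even convex function of the Hessian which is finite near the origin and tends to infinity. Then the membrane with energy $\sum_xV(\nabla^2\vr_x)$ converges to a Gaussian clamped plate. Examples are $|\nabla^2\vr|^p$ with $p\ge1$, and the uniform measure on surfaces with $|\nabla^2\vr|\le1$. In $d=2,3$ the convergence is uniform. In $d\ge4$ it holds in $H^{-s}$ for all $s>(d-4)/2$. For the hinge model on the triangular lattice the limit is a multiple of the continuum membrane model.
\item The same holds for derivatives of any order, for fields with values in $\R^m$, and in the presence of further even convex interactions of finite range.
\item For even potentials, the mixed model in the question above converges to a Gaussian free field as soon as $V_1$ tends to infinity, whatever $V_2$ is. When $V_1\equiv0$ we cover every uniformly convex $V_2$, but not degenerate ones.
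\end{itemize}

The proof shows that the Cram\'er--Rao inequality is asymptotically an equality, which forces Gaussian fluctuations. It has two parts. First we prove that the Helffer--Sj\"ostrand form is coercive on large scales, although the Hessian of $H$ may vanish almost everywhere. As in \citet{MP22} we go around a sparse bad set. Its sparseness comes from a bound in the spirit of \citet{Rue76}, which we derive from the inequality of \citet{And55}. Hard constraints are handled with cut-offs that adapt to the configuration, an idea used by \citet{Ric07} and \citet{MiP15}. Secondly we observe the field through Gaussian noise, as in stochastic localisation and the Polchinski flow \citep{Eld13,BBD24}. The conditional field is massive, so its response is local, and the Fisher information is monotone in the strength of the noise. This identifies the effective operator. Monotone coarse-grained quantities play a similar role in \citet{AKM19}.

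We leave open the following questions.
\begin{itemize}[leftmargin=*]
\item What happens for potentials which are not even, or around a curved profile?
\item In $d=2k$, does the centred maximum of these fields converge in law?
\end{itemize}

\subsection*{Structure of the paper}
In Section~\ref{sec:main} we state the theorem and reduce it to two propositions. Section~\ref{sec:prelim} contains a priori estimates. The two propositions are proved in Sections~\ref{sec:coer} and~\ref{sec:hom}. Appendix~\ref{app} contains the convex geometry behind the local coercivity estimate.

\subsection*{Notation}
Distances on $\Z^d$ are taken in the supremum norm, and $B(x,r)$ is the lattice cube of radius $r$. Two sites are $*$-adjacent if they are at distance one. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the product and norm of $\ell^2(\Z^d)$. We put $\nabla_iv(x)=v(x+e_i)-v(x)$, and $\nabla^jv$ is the collection of all differences of order $j$. For functions on $\R^d$ the same symbol denotes derivatives. The constants $c,C>0$ may change from line to line.

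Let $\cP$ be the space of $\R^m$-valued polynomials of degree less than $k$. The Taylor polynomial $P_yv\in\cP$ is defined by $\nabla^j(v-P_yv)(y)=0$ for $j<k$. It depends only on $v$ in $B(y,k)$. If every point of $A$ is joined to $y$ by a path in $A$ of length at most $r$, summation along paths gives
\begin{equation}\label{eq:taylor}
\max_A|\nabla^j(v-P_yv)|\le Cr^{k-j}\max_A|\nabla^kv|,\qquad j\le k .
\end{equation}
We use freely the Poincar\'e inequality $\|\nabla^jv\|\le CN\|\nabla^{j+1}v\|$ for $v$ supported in a cube of side $CN$.

\section{Convergence of the rescaled field}\label{sec:main}

\subsection{Discretisation set-up}
Fix $d\ge2$, $k\ge1$, $m\ge1$ and a range $\rho\ge k$. For $\vr:\Z^d\to\R^m$ let
\[
H(\vr)=\sum_{x\in\Z^d}U_x(\vr),\qquad U_x(\vr)=V(\nabla^k\vr(x))+W\big((\vr_{x+y})_{y\in B(0,\rho)}\big).
\]
The functions $V$ and $W$ take values in $[0,\infty]$. They are convex, even and lower semicontinuous, and they vanish at the origin. We assume:
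\begin{itemize}
\item[(V)] $V$ is finite near the origin, and $V(p)\to\infty$ as $|p|\to\infty$;
\item[(W)] $W$ is unchanged by adding an element of $\cP$, and is finite in a neighbourhood of every polynomial $P$ of degree at most $k$ with $V(\nabla^kP)=0$.
\end{itemize}
Note that $W\equiv0$ is allowed. Let $D\subset\R^d$ be a bounded Lipschitz domain, let $\Lambda=ND\cap\Z^d$, and let $\vr$ have the law \eqref{eq:law}. The rescaled field $\Psi_N:\R^d\to\R^m$ is the multilinear interpolation of
\[
\Psi_N(x/N)=N^{d/2-k}\vr_x,\qquad x\in\Z^d .
\]

\subsection{Description of the limiting field}
By a \emph{form} we mean an expression $\bar a(h',h)=\int\nabla^kh'\cdot\mathbf a\nabla^kh$ with a constant matrix $\mathbf a$. Its operator $\cL$, of order $2k$, is defined by $\bar a(h',h)=\int h'\cdot\cL h$ for test functions $h,h'$. The form is \emph{elliptic} if it is symmetric and $\bar a(h,h)\ge c\int|\nabla^kh|^2$ for all $h\in C_c^\infty(\R^d)$. In that case let $\Psi_D$ be the centred Gaussian field with
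\[
\var(\Psi_D,f)=\sup_{h\in H^k_0(D)}\Big(2\int f\cdot h-\bar a(h,h)\Big),\qquad f\in C_c^\infty(\R^d).
\]
Its covariance is the Green's function of $\cL$ in $D$ with Dirichlet boundary conditions. For $\cL=\Delta^2$ it is the continuum membrane model.

\begin{theorem}[Scaling limit]\label{thm:main}
Assume {\rm(V)} and {\rm(W)}. There is an elliptic form $\bar a$, depending only on $V$ and $W$, such that the following holds for every bounded Lipschitz domain $D$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $d\ge2k$, then $\Psi_N$ converges in law to $\Psi_D$ in $H^{-s}(\R^d)$ for every $s>d/2-k$.
\item If $d<2k$, then $\Psi_N$ converges in law to $\Psi_D$ in the uniform topology. The limit is almost surely H\"older continuous with every exponent $\eta<\min(1,k-d/2)$.
\end{enumerate}
\end{theorem}

The continuous mapping theorem gives the limit of the maximum.

\begin{corollary}
If $m=1$ and $d<2k$, then $N^{d/2-k}\max_x\vr_x$ converges in law to $\max\Psi_D$.
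\end{corollary}

Suppose $m=1$ and that $H$ is invariant under a finite group of linear automorphisms of $\Z^d$. Applying the theorem to an invariant domain shows that $\cL$ is invariant too. The cubic group gives $\cL=-a\Delta$ for $k=1$, and $\cL=a\Delta^2+b\sum_i\partial^4/\partial x_i^4$ for $k=2$.

\begin{corollary}
Let all potentials below be even, convex, lower semicontinuous and finite near the origin, and let $m=1$.
\begin{enumerate}[label={\rm(\alph*)}]
\item On the triangular lattice let $H=\sum v(\vr_x+\vr_y-\vr_{x'}-\vr_{y'})$, where the sum is over edges $xy$ and $x',y'$ are the two common neighbours of $x$ and $y$. If $v$ is not constant, the scaling limit is a positive multiple of the continuum membrane model.
\item Let $H=\sum_xV_1(\nabla\vr(x))+\sum_xV_2(\Delta\vr(x))$. If $V_1$ tends to infinity, Theorem~\ref{thm:main} applies with $k=1$. If $V_1\equiv0$ and $V_2(s)-cs^2$ is convex for some $c>0$, it applies with $k=2$.
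\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that the potentials vanish at the origin. In (a), identify the lattice with $\Z^2$. Up to sign, the three types of edges give the differences $\nabla_1\nabla_2$, $\nabla_1^2-\nabla_1\nabla_2$ and $\nabla_2^2-\nabla_1\nabla_2$, so (V) holds with $k=2$. A homogeneous quartic polynomial with hexagonal symmetry is a multiple of the fourth power of the Euclidean norm, so $\cL=a\Delta^2$. In the first part of (b) take $W=V_2(\Delta\vr(0))$, which is finite near affine functions. In the second part take $V=c\sum_{i,j}(\nabla_i\nabla_j\vr)^2$ and $W=V_2(\Delta\vr)-c(\Delta\vr)^2$.
\end{proof}

\subsection{Proof of the scaling limit (Theorem~\ref{thm:main})}
The proof rests on two propositions. For $f:\Z^d\to\R^m$ of finite support let
\[
\|f\|_*=\sup\big\{\la f,v\ra:\ \|\nabla^kv\|\le1,\ v(x)=0\text{ if }\dist(x,\Lambda)>\sqrt N\big\}.
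\]

\begin{proposition}\label{prop:var}
For every $\eps>0$, all large $N$ and all $f$,
\[
\var\la f,\vr\ra\le C\|f\|_*^2+N^\eps\|f\|^2 .
\]
\end{proposition}

For smooth $f$ and $h$ we use the dual scalings
\[
f_N(x)=N^{-k-d/2}f(x/N),\qquad h^N(x)=N^{k-d/2}h(x/N).
\]
Let $\xi$ be a standard Gaussian vector in $(\R^m)^\Lambda$, independent of $\vr$. For an integer $\ell\ge1$ put $\psi=\vr+\sqrt\ell\,\xi$, and let $p$ be the density of $\psi$. For $h\in C_c^\infty(D)$ the \emph{score} and the \emph{Fisher information} are
\[
Y=-\frac{\mathrm d}{\mathrm dt}\log p(\psi+th^N)\Big|_{t=0},\qquad I(N,\ell;h)=\E Y^2 .
\]

\begin{proposition}\label{prop:hom}
There are $\alpha_0\in(0,1)$ and a symmetric form $\bar a$, not depending on $D$, such that for all $h\in C_c^\infty(D)$
\[
\lim_{N\to\infty}I(N,\lfloor N^{\alpha_0}\rfloor;h)=\bar a(h,h),\qquad
\limsup_{N\to\infty}\var\la(\cL h)_N,\vr\ra\le\bar a(h,h).
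\]
\end{proposition}

\subsubsection{Tightness and H\"older continuity}
The fields $\Psi_N$ are centred and supported in a fixed ball. Let $d<2k$ and $\eta<\min(1,k-d/2)$. By the Poincar\'e inequality,
\[
\|f\|_*^2\le C\int_{[-\pi,\pi]^d}\frac{|\hat f(\theta)|^2}{|\theta|^{2k}+N^{-2k}}\,\mathrm d\theta .
\]
Take $f=\one_x-\one_y$ in one component, so that $|\hat f(\theta)|\le C|\theta|^\eta|x-y|^\eta$. Proposition~\ref{prop:var} gives $\E|\Psi_N(t)-\Psi_N(t')|^2\le C|t-t'|^{2\eta}$ at lattice points, and hence everywhere. All moments of a log-concave variable are comparable. Kolmogorov's criterion therefore gives tightness and the H\"older continuity of the limit.

Let $d\ge2k$. For $\zeta\in[-\pi N,\pi N]^d$ take $f(x)=N^{-k-d/2}\mathrm e^{-\mathrm i\zeta\cdot x/N}$ on $B(0,CN)$. Summation by parts gives $\|f\|_*\le C(1+|\zeta|)^{-k}$, so $\E|\la f,\vr\ra|^2\le C(1+|\zeta|)^{\eps-2k}$. For $j\in\Z^d$, the Fourier transform of $\Psi_N$ at $\zeta+2\pi Nj$ is a multiple of $\la f,\vr\ra$, and the squares of the multipliers have a bounded sum. Hence $\E\|\Psi_N\|^2_{H^{-s}}\le C$ for all $s>d/2-k$. Tightness follows from Rellich's theorem.

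\subsubsection{Convergence of the marginals}
Let $f\in C_c^\infty(\R^d)$. Since $\|\cdot\|_*\le CN^k\|\cdot\|$, Proposition~\ref{prop:var} shows that $(\Psi_N,f)-\la f_N,\vr\ra\to0$ in $L^2$. If $v_N$ is as in the definition of $\|\cdot\|_*$, the functions $N^{d/2-k}v_N(\lfloor N\cdot\rfloor)$ are bounded in $L^2$. Their weak limits $v$ satisfy $\int|\nabla^kv|^2\le1$ and vanish outside $\overline D$, so they belong to $H^k_0(D)$. Thus
\begin{equation}\label{eq:dom}
\limsup_{N\to\infty}\var\la f_N,\vr\ra\le C\|f\|^2_{H^{-k}(D)} .
\end{equation}

Let $h\in C_c^\infty(D)$, $\ell=\lfloor N^{\alpha_0}\rfloor$ and $X=\la f_N,\psi\ra$. Then $X-\la f_N,\vr\ra\to0$ in $L^2$. Integration by parts gives, for smooth Lipschitz $F$,
\begin{equation}\label{eq:stein}
\E[YF(X)]=\la f_N,h^N\ra\,\E F'(X).
\end{equation}
With $F(X)=X$, the Cauchy--Schwarz inequality and \eqref{eq:dom} yield $(\int f\cdot h)^2\le C\|f\|_{H^{-k}(D)}^2\,\bar a(h,h)$. Since $f$ is arbitrary, $\bar a$ is elliptic.

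Now take $f=\cL h$, so that $\la f_N,h^N\ra\to\bar a(h,h)$. By \eqref{eq:stein} and Proposition~\ref{prop:hom},
\[
\limsup_{N\to\infty}\E(X-Y)^2\le\bar a(h,h)-2\bar a(h,h)+\bar a(h,h)=0 .
\]
So by \eqref{eq:stein} the characteristic function $\phi_N$ of $X$ satisfies $\phi_N'(t)=-t\,\bar a(h,h)\phi_N(t)+o(1)$ locally uniformly. Hence $X$ converges to a centred Gaussian variable with variance $\bar a(h,h)=\var(\Psi_D,f)$. By ellipticity $\cL C_c^\infty(D)$ is dense in $H^{-k}(D)$, and \eqref{eq:dom} extends the convergence to all $f\in C_c^\infty(\R^d)$. This proves Theorem~\ref{thm:main}.\qed

\section{A priori estimates}\label{sec:prelim}

\subsection{Regularisation and conventions}
Define $V_n$ by convolving $\inf_q(V(q)+n|\cdot-q|^2)$ with an even mollifier of radius $1/n$ and subtracting the value at the origin. Define $W_n$ likewise. These functions are smooth, even, convex and nonnegative, have bounded Hessians, and converge pointwise to $V$ and $W$. Moreover $c|p|-C\le V_n(p)\le V(p)+1/n$ and $W_n\le W+1/n$, and $W_n$ is invariant under $\cP$. For fixed $N$ the corresponding laws converge to \eqref{eq:law} in total variation and with all moments. \emph{From now on we work with $V_n,W_n$ and drop the index, unless we say otherwise. All estimates are uniform in $n\ge n_0$.}

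We call the restriction of $\vr$ to $B(x,\rho)$, modulo $\cP$, the \emph{window} at $x$. Its norm is $[\vr]_x=\min_{P\in\cP}\max_{B(x,\rho)}|\vr-P|$. Fix $\eps_0$ such that $U_x\le1$ when $[\vr]_x\le\eps_0$. By convexity,
\begin{equation}\label{eq:conv}
U_x\Big(\sum_ia_i\vr^i+e\Big)\le\max\big(1,\max_iU_x(\vr^i)\big)\quad\text{if }a_i\ge0\text{ and }\sum_ia_i+\frac{[e]_x}{\eps_0}\le1 .
\end{equation}
Since $D$ is Lipschitz it has the \emph{cone property}: for every $x$ there is a cone $\Gamma$ with vertex $0$, aperture $c$ and length $cN$ such that $y+\Gamma$ avoids $\Lambda$ for all $y\in B(x,cN)\setminus\Lambda$.

A quantity is \emph{negligible}, written $\ngl$, if it is $O(N^{-q})$ for every $q$. An event is \emph{overwhelming} if its complement has negligible probability. We denote by $\alpha>0$ an arbitrarily small fixed exponent, and $N$ is large depending on $\alpha$. We shall use three measures.
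\begin{itemize}
\item[(M0)] The law of $\vr$.
\item[(M1)] The law of $\vr$ tilted by $\exp(-t\|\vr\one_\Sigma\|^2)$, where $t\le N^C$ and $\Sigma=B(x_0,3R+2\rho)\setminus B(x_0,3R)$. Here $N^\alpha\le R\le\sqrt N$ and $B(x_0,4R)\subset\Lambda$. In this case our definitions and statements only concern sites of $B(x_0,2R)$.
\item[(M2)] The conditional law $\nu$ of $\vr$ given $\psi=\vr+\sqrt\ell\,\xi$, where $N^\alpha\le\ell\le N$. Its potential is $H+\frac\tau2\|\vr-\psi\|^2$ with $\tau=1/\ell$. In this case functions may depend on $\psi$, and $\E$ includes the average over $\psi$.
\end{itemize}

A \emph{vector field} is a function $z$ of $\vr$ with values in $(\R^m)^\Lambda$, extended by zero to $\Z^d$, which is square integrable together with its derivative $\partial z$ in $\vr$. In (M2) the derivative is taken at fixed $\psi$. Its energy is
\[
e_x(z)=|\partial z(x)|^2+U_x''(z,z),\qquad\cE_A(z)=\E\sum_{x\in A}e_x(z),\qquad\cE=\cE_{\Z^d}.
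\]
We abbreviate $U_x''(z,z)$ to $U''_x(z)$. If $\Phi$ is the potential of the measure in use, we put $\partial^*z=\Phi'\cdot z-\operatorname{div}z$ and $\cQ(z)=\E(\|\partial z\|^2+\Phi''(z))$. Thus $\cQ=\cE$ in (M0), $\cQ\ge\cE$ in (M1), and $\cQ(z)=\cE(z)+\tau\E\|z\|^2$ in (M2).

\begin{fact}\label{fact}
Let $\mu\propto\mathrm e^{-\Phi}$ be a probability measure, with $\Phi$ smooth and convex and $\Phi''$ bounded.
\begin{enumerate}[label={\rm(\alph*)}]
\item One has $\mu(F\,\partial^*z)=\mu(z\cdot\partial F)$ and $\mu((\partial^*z)^2)\le\mu(\|\partial z\|^2+\Phi''(z))$. If $v$ is a gradient, then $\mu(\partial^*z\,\partial^*v)=\mu(\partial z\cdot\partial v+\Phi''(z,v))$.
\item The semigroup $T_t=\mathrm e^{-t\partial^*\partial}$ satisfies $|\partial T_tF|\le t^{-1/2}\sup|F|$. If $\Phi''\ge\tau\ge0$, then $|\partial T_tF|\le\mathrm e^{-\tau t}\sup|\partial F|$ and $\tau\var_\mu F\le\mu|\partial F|^2$.
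\item One has $\var_\mu F\le C\,\tr\cov(\mu)\,\mu|\partial F|^2$ with a universal constant $C$.
\end{enumerate}
\end{fact}
Part (a) is integration by parts. For (b) see \citet{BGL14}, and for (c) see \citet{KLS95} and \citet{Bob99}. Applying (a) to linear $F$ bounds the mean of $z$, and (c) bounds its variance. Hence
\begin{equation}\label{eq:gap}
\mu\|z\|^2\le C\,\tr\cov(\mu)\;\mu\big(\|\partial z\|^2+\Phi''(z)\big).
\end{equation}

\subsection{A product bound}
The windows which vanish on a prescribed subset of $B(0,\rho)$ form a linear space $E$, and there are finitely many such spaces. For a function $F\ge0$ of the window let
\[
\mathfrak m(F)=\max_E\int_EF\,\mathrm e^{-U_0/2-c[\,\cdot\,]_0},
\]
with $c$ a small constant. For $\eps\le1$ and $M\ge1$ we have
\begin{equation}\label{eq:weights}
\mathfrak m(\mathrm e^{U_0/4})\le C,\qquad\mathfrak m\big(\one\{U_0((1+\eps)\,\cdot)>M\}\big)\le C(\eps+\mathrm e^{-M/2}).
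\end{equation}
Indeed, shrinking the convex set $\{U_0\le M\}$ by the factor $1+\eps$ retains at least a fraction $(1+\eps)^{-\dim E}$ of its mass for the weight $\mathrm e^{-c[\,\cdot\,]_0}$.

\begin{lemma}\label{lem:product}
Let the points of $A$ be at mutual distance at least $10\rho$, and let $F_x\ge0$ be a function of the window at $x$. Then
\[
\E\prod_{x\in A}F_x\le\prod_{x\in A}C\,\mathfrak m(F_x).
\]
Moreover $\prob(|\nabla^k\vr(x)|>s)\le C\mathrm e^{-cs}$. In {\rm(M1)} this last bound holds for all $x\in\Z^d$.
\end{lemma}

\begin{proof}
For $x\in A$ let $\eta^x=(\nabla^k\vr(y))_{y\in B(x,3\rho)}$. Let $H^x$ be the sum of the $V$-terms at the sites of $B(x,3\rho)$ and of the $W$-terms at the sites of $B(x,2\rho)$. By \eqref{eq:taylor}, $H^x$ is a function of $\eta^x$ which is bounded near the origin, and $[\vr]_x\le C|\eta^x|$. Also $H^x\ge U_x/2+c|\eta^x|-C$.

Call the heights in $B(x,\rho)\cap\Lambda$, $x\in A$, inner and the remaining ones outer. The rest $H^{\rm out}$ of the potential is an even convex function of the outer heights alone. The inner heights at $x$ move $\eta^x$ injectively along a subspace. The component $b_x$ of $\eta^x$ orthogonal to this subspace is a linear function of the outer heights. Integrating over the inner heights at $x$ we get
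\[
\int F_x\,\mathrm e^{-H^x}\le C\mathrm e^{-c|b_x|}\,\mathfrak m(F_x),\qquad\int\mathrm e^{-H^x}\ge c\,\one\{b_x\in J_x\},
\]
where $J_x$ is a small centred cube. Let $\gamma$ be the image of the measure $\mathrm e^{-H^{\rm out}}$ under $b=(b_x)_{x\in A}$, and let $J=\prod_xJ_x$. The Pr\'ekopa--Leindler inequality and evenness give $\gamma(J)^2\ge\gamma(b+J)\gamma(-b+J)=\gamma(b+J)^2$. We tile the range of $b$ by translates of $J$. The integral of $\prod_x F_x$ is then at most $\gamma(J)\prod_xC\mathfrak m(F_x)$, while the partition function is at least $c^{|A|}\gamma(J)$.

For the last statement repeat the argument with no inner heights, $H^x=V(\nabla^k\vr(x))$ and $b_x=\nabla^k\vr(x)$.
\end{proof}

In particular all moments of $\|\vr\|$ are polynomially bounded. A random weight $w:\Z^d\to[0,N^C]$ is \emph{admissible} if, with overwhelming probability, $\max w\le N^{o(1)}$ and $\sum_Qw\le C|Q|$ for all cubes $Q$ of side at least $N^\alpha$. We require that this last constant $C$ does not depend on $\alpha$.

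\begin{lemma}\label{lem:clusters}
Let $r$ be fixed and let $\mathcal Y\subset B(0,CN)$ be a random set. Suppose that $\prob(A\subset\mathcal Y)\le\eps^{|A|}$ whenever the points of $A$ are at mutual distance at least $r$, and that $\eps r^d$ is smaller than a constant depending on $d$. Let $\cC$ run over the $*$-connected components of $\bigcup_{y\in\mathcal Y}B(y,r)$. With overwhelming probability they all have diameter less than $\log^2N$. For every $q$ the weight
\[
w_y=1+\sum_\cC|\cC|^q\,\one\{\dist(y,\cC)\le q|\cC|\}
\]
is admissible.
\end{lemma}

\begin{proof}
Tile $\Z^d$ by cubes of side $r$ and mark the tiles which meet $\mathcal Y$. Any $j$ tiles are all marked with probability at most $\eps_1^j$, where $\eps_1=(\eps r^d)^{2^{-d}}$. Link two tiles if they are at most three tiles apart. At most $C^j$ linked sets of $j$ tiles contain a given tile, which proves the first claim.

Let $S$ be the sum of $|T|^{q'}$ over the maximal linked sets $T$ of marked tiles which meet a cube $Q$ and have at most $\log^2N$ tiles. Put $\lambda=(\log N)^{-2q'}$. Distinct maximal sets are disjoint, so expanding the product over them gives
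\[
\E\,\mathrm e^{\lambda S}\le\exp\Big(\sum_T(\mathrm e^{\lambda|T|^{q'}}-1)\,\eps_1^{|T|}\Big)\le\mathrm e^{C\lambda|Q|},
\]
where $T$ now runs over all linked sets of at most $\log^2N$ tiles meeting $Q$. Thus $\prob(S>2C|Q|)\le\mathrm e^{-C\lambda|Q|}$, which is negligible if $Q$ has side at least $N^\alpha$. Take $q'=q+d$.
\end{proof}

\subsection{Cut-offs adapted to the configuration}
Near a hard constraint $U_x''$ is not bounded uniformly in $n$, even on average. We therefore use cut-offs which are constant there.

Let $\delta>0$ be small and let $\mathfrak n_x=\inf\{s>0:U_x(\vr/s)\le1/\delta\}$. This seminorm is at most $[\vr]_x/\eps_0$. Let $\beta_x$ be $0$ if $\mathfrak n_x\le1-2\delta$, be $1$ if $\mathfrak n_x\ge1-\delta$, and be linear in $\mathfrak n_x$ in between. Define $\beta'_x$ in the same way with the thresholds $1-3\delta$ and $1-2\delta$. In (M1) both are set to zero outside $B(x_0,2R)$. By Lemma~\ref{lem:product} and \eqref{eq:weights} we can fix $\delta$ so that Lemma~\ref{lem:clusters} applies to $\{x:\beta'_x>0\}$ with $r=10\rho$.

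If $\beta_x<1$, then $U_x$ is bounded on a ball of fixed radius around $\vr$ by \eqref{eq:conv}, and so $|U_x'|\le C$. Let $F$ be a function of class $H^1$, bounded by $N^C$, which vanishes unless $\beta<1$ on $B(y,\rho)$. Let $H_{yy}$ be the Laplacian of $H$ in the variable $\vr_y$. One integration by parts in $\vr_y$ gives
\begin{equation}\label{eq:trace}
\E[H_{yy}F^2]\le C\,\E[F^2+|\partial F|^2]+\ngl .
\end{equation}
In (M2) we used that $\tau|\vr_y-\psi_y|=\sqrt\tau|\xi_y|\le1$ with overwhelming probability. One may insert on both sides the indicator of an event which does not depend on $\vr_y$.

Give a pair of sites $x,x'$ the strength $\max\{\beta_y:x,x'\in B(y,3\rho)\}$, or zero if there is no such $y$. Let $\omega(x,y)$ be the maximum, over chains from $x$ to $y$, of the smallest strength in the chain, with $\omega(x,x)=1$. The \emph{cluster} of $x$ is $\{y:\omega(x,y)>0\}$. Put
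\[
\theta(x,y)=\frac{\omega(x,y)}{\sum_{y'}\omega(x,y')},\qquad s_x=\rho+\text{the largest diameter of a cluster meeting }B(x,\rho).
\]
The functions $\omega(x,y)$ are $C$-Lipschitz in $\vr$. Hence $\theta(x,\cdot)$ and, almost everywhere, $\partial\theta(x,\cdot)$ are supported in the cluster of $x$, and $|\partial\theta(x,y)|\le Cs_x^d$. The key property is that
\begin{equation}\label{eq:rigid}
\theta(x',\cdot)=\theta(x,\cdot)\text{ for all }x'\in B(x,\rho),\text{ unless }\beta<1\text{ on }B(x,2\rho).
\end{equation}
Define $\omega'$ from $\beta'$ in the same way, and let
\[
\kappa=1-\max\{\omega'(x,y):|x-y|\ge\log^2N\}.
\]
This function is $C$-Lipschitz and equals $1$ with overwhelming probability. Where $\kappa>0$, all clusters have diameter less than $\log^2N$. A vector field is \emph{tame} if it is bounded by $N^C$ and vanishes where $\kappa=0$. For a deterministic function $\vartheta:\Z^d\to[0,1]$ and a vector field $z$ we set
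\[
\tilde\vartheta(x)=\sum_y\theta(x,y)\vartheta(y),\qquad\Pi z(x)=\sum_y\theta(x,y)\,(P_yz)(x).
\]

\begin{lemma}\label{lem:cut}
\begin{enumerate}[label={\rm(\alph*)},leftmargin=*]
\item If $\vartheta$ is $1/r$-Lipschitz and $z$ is tame, then
\[
\E\,e_x(\tilde\vartheta z)\le2\,\E\,e_x(z)+N^{o(1)}r^{-2}\,\E\sum_{y\in B(x,\rho)}\big(|z(y)|^2+|\partial z(y)|^2\big)+\ngl .
\]
One may insert the indicator of an event which does not depend on the heights in $B(x,\rho)$. If $\vartheta$ is constant on $B(x,2\log^2N)$, then $e_x(\tilde\vartheta z)=\vartheta(x)^2e_x(z)$.
\item There is an admissible weight $w$ with the following property. If $z$ is bounded by $N^C$ and vanishes within distance $cN$ of $\Lambda^c$, then $z'=\kappa(\Pi z-z)$ satisfies
\[
\E\big[H''(\kappa\Pi z)+\|z'\|^2+\|\partial z'\|^2\big]\le\E\sum_yw_y|\nabla^kz(y)|^2+N^{o(1)}\E\|\partial\nabla^kz\|^2+\ngl .
\]
\end{enumerate}
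\end{lemma}

\begin{proof}
All terms of $H$ are convex, so $U_x''(\zeta)\le C\sum_{y\in B(x,\rho)}H_{yy}|\zeta(y)|^2$ for every $\zeta$ vanishing outside $\Lambda$.

(a) On $B(x,\rho)$ write $\tilde\vartheta z=\tilde\vartheta(x)z+\zeta$. Where $\kappa>0$, both $\tilde\vartheta-\tilde\vartheta(x)$ and $\partial\tilde\vartheta$ are at most $N^{o(1)}/r$ on this cube. By \eqref{eq:rigid} we may apply \eqref{eq:trace} to the entries of $\zeta$, and the bound follows. The last assertion holds because clusters are small where $\kappa>0$.

(b) On $B(x,\rho)$ the field $\Pi z$ is the sum of the polynomial $\sum_y\theta(x,y)P_yz\in\cP$ and of
\begin{equation}\label{eq:zeta}
\zeta(x')=\sum_y\big(\theta(x',y)-\theta(x,y)\big)\big(P_yz(x')-z(x')\big).
\end{equation}
Thus $U_x''(\Pi z)=U_x''(\zeta)$, and \eqref{eq:trace} applies to $\kappa\zeta$ by \eqref{eq:rigid}. By \eqref{eq:taylor}, $\zeta$ and $\Pi z-z$ are bounded on $B(x,\rho)$ by $Cs_x^C\max_{B(x,3s_x)}|\nabla^kz|$. Their derivatives obey the same bound with $|\nabla^kz|+|\partial\nabla^kz|$ in place of $|\nabla^kz|$. The terms containing $\partial\kappa$ are negligible. This proves the claim with $w_y=C\sum_xs_x^C\one\{|x-y|\le3s_x\}$. This weight is $N^{o(1)}$ where $\kappa>0$, and it is admissible by Lemma~\ref{lem:clusters}.
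\end{proof}

Next we show that the Helffer--Sj\"ostrand equation can be solved by tame fields, up to a negligible error.

\begin{lemma}\label{lem:HS}
Let $G$ have supremum norm, or Lipschitz constant in $\vr$, at most $N^C$. Let $\bar G=G-\E G$ in {\rm(M0)} and {\rm(M1)}, and $\bar G=G-\nu G$ in {\rm(M2)}. There is a gradient field $v$, bounded by $N^C$, such that $\E(\partial^*v-\bar G)^2$ and $\cQ(v-\kappa v)$ are negligible. In {\rm(M2)}, $\partial^*v=\bar G$. In particular $u=\kappa v$ is tame, and
\[
\E(\partial^*u-\bar G)^2=\ngl,\qquad\cQ(u)=\E\bar G^2+\ngl .
\]
\end{lemma}

\begin{proof}
Let $v=\partial\int_0^{t_1}T_t\bar G\,\mathrm dt$, so that $\partial^*v=\bar G-T_{t_1}\bar G$. In (M2) take $t_1=\infty$. Otherwise the spectral gap is at least $N^{-C}$ by Fact~\ref{fact}(c), and we take for $t_1$ a larger power of $N$. The pointwise bound follows from Fact~\ref{fact}(b). With $\zeta=1-\kappa$, Fact~\ref{fact}(a) gives
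\[
\cQ(\zeta v)=\cQ(\zeta^2v,v)+\E|\partial\zeta|^2\|v\|^2=\E\big[\zeta^2(\partial^*v)^2-(\partial^*v)\,v\cdot\partial(\zeta^2)+|\partial\zeta|^2\|v\|^2\big].
\]
The integrand has polynomially bounded second moment and vanishes with overwhelming probability.
\end{proof}

\section{Coercivity}\label{sec:coer}

\subsection{Good sites}
Let $K$ be fixed, let $L$ be large depending on $K$, and put $\lambda=\lceil L^{1/4}\rceil$. Let $\bar\vr(y)$ be the average of $\vr$ over $B(y,\lambda)$. With $\delta_1$ a small constant, we call $x$ \emph{$L$-good} if
\begin{equation}\label{eq:good}
U_y\big((1+L^{-K})\vr\big)\le\lambda\quad\text{and}\quad U_y\big((1+\delta_1)\bar\vr\big)\le1/\delta_1\qquad\text{for all }y\in B(x,4L),
\end{equation}
and \emph{$L$-bad} otherwise. We claim that, if the points of $A$ are at mutual distance at least $10L$,
\begin{equation}\label{eq:bad}
\prob(\text{all sites of }A\text{ are $L$-bad})\le L^{(2d-K)|A|}.
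\end{equation}

Suppose that at least half of the sites $y'\in B(y,\lambda)$ satisfy $U_{y'}((1+4\delta_1)\vr)\le1/(4\delta_1)$, and that the average of $U_{y'}(\vr)$ over this cube is at most $1/(4\delta_1)$. Then the second condition in \eqref{eq:good} holds at $y$ by convexity, since $\frac12(1+\delta_1)(1+(1+4\delta_1)^{-1})\le1$. So if that condition fails, one of two things happens on a $10\rho$-separated subset of $B(y,\lambda)$. Either $c\lambda^d$ of its sites violate the bound on $U_{y'}((1+4\delta_1)\vr)$, or the sum of $U_{y'}(\vr)$ over it exceeds $c\lambda^d/\delta_1$. Hence the indicator that $x$ is bad is at most a sum of products of functions of separated windows. When each factor $F$ is replaced by $C\mathfrak m(F)$, by \eqref{eq:weights} this sum is at most
\[
CL^d\Big(L^{-K}+\mathrm e^{-\lambda/2}+C^{\lambda^d}\big(\delta_1^{c\lambda^d}+\mathrm e^{-c\lambda^d/\delta_1}\big)\Big).
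\]
We fix $\delta_1$ so small that the last term is at most $\mathrm e^{-\lambda}$. Then \eqref{eq:bad} follows from Lemma~\ref{lem:product}.

Near a good site the conditional law reaches the places where $V$ is curved. This gives the following lemma, which we prove in Appendix~\ref{app}.

\begin{lemma}\label{lem:local}
There are constants $r_0,r_1$ with the following property. Let $L\le\log N$ be large depending on $K$, and let $\mu_x$ be the conditional law of $\vr$ given the heights outside $B(x,L)$. There is an event $\mathcal F_x$, determined by these heights and containing $\{x\text{ is $L$-good}\}$, on which $\tr\cov(\mu_x)\le\exp(L^{d+2})$ and
\begin{multline}\label{eq:local}
|\nabla^kv(x)|^2\le\exp(L^{d+2})\,\mu_x\Big[\sum_{y\in B(x,r_1)}e_y(u)+|\nabla^k(u-v)(y)|^2\Big]\\
+\tfrac12\one\{\dist(x,\Lambda^c)\le r_0\}\max_{B(x,r_1)}|\nabla^kv|^2
\end{multline}
for every vector field $u$ and every constant vector $v\in(\R^m)^\Lambda$.
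\end{lemma}

\subsection{A crude bound at all sites}
We first control the bad sites too, at the price of a factor $N^{o(1)}$.

\begin{lemma}\label{lem:crude}
In {\rm(M0)}, and in {\rm(M1)} for $x\in B(x_0,3R/2)$, every tame $u$ satisfies
\[
\E|\nabla^ku(x)|^2\le N^{o(1)}\cE_{B(x,\log^7N)}(u)+\ngl .
\]
\end{lemma}

\begin{proof}
Let $M=\lceil\log^3N\rceil$ and $L=\lfloor(\log N)^{1/(2d+4)}\rfloor$, so that $\exp(L^{d+2})=N^{o(1)}$. For $1\le i\le M$ let $B_i=B(x,10iM)$, and let $\mu^i$ be the conditional law given the heights outside $B_i$. Define the annuli
\[
A_i^j=\big\{y:\big||y-x|-(10i-5)M\big|\le jM\big\},\qquad j=1,\dots,4 .
\]

\emph{Step 1: some annulus is conditionally good.} Let $E_i$ be the event that $A_i^4$ contains an $L$-bad site. It is determined by the heights outside $B_{i-1}$. So the variables $\one_{E_i}-\mu^i(E_i)$, taken in decreasing order of $i$, are martingale differences. By Azuma's inequality their sum is at least $-M/4$ with overwhelming probability. By \eqref{eq:bad}, the probability that at least $M/4$ of the $E_i$ occur is at most $2^M(|B_M|L^{2d-K})^{M/4}$. This is negligible if $K=K(d)$ is large. Hence with overwhelming probability $\mu^i(E_i)\le1/2$ for some $i$.

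Next apply \eqref{eq:taylor} with a Taylor polynomial of $\vr$ based at distance $k+1$ from $B_i$. Together with the tail bound of Lemma~\ref{lem:product}, it shows that $\tr\cov(\mu^i)\le\log^CN$ with overwhelming probability. So the union of the events
\[
G_i=\{\mu^i(E_i)\le1/2,\ \tr\cov(\mu^i)\le\log^CN\}
\]
is overwhelming. As $u$ is bounded by $N^C$, it is enough to estimate $\E[\one_{G_i}|\nabla^ku(x)|^2]$.

\emph{Step 2: the annulus.} On $G_i$ put $v=\mu^i(u)$ and $\mathfrak e=\mu^i(\sum_{y\in B_i}e_y(u))$. By Fact~\ref{fact}(c), $\mu^i|\nabla^k(u-v)(y)|^2\le N^{o(1)}\mathfrak e$ for $y$ within distance $r_1$ of $A_i^4$. For $y\in A_i^4$ we have $\mu^i(\mathcal F_y)\ge1/2$. Averaging \eqref{eq:local} over $\mathcal F_y$ therefore gives
\[
|\nabla^kv(y)|^2\le N^{o(1)}\mathfrak e+\tfrac12\max_{B(y,r_1)}|\nabla^kv|^2 .
\]
We iterate this $\lfloor M/r_1\rfloor$ times and use that $v$ is bounded by $N^C$. The result is
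\begin{equation}\label{eq:annulus}
\mu^i|\nabla^ku(y)|^2\le N^{o(1)}\mathfrak e+\ngl,\qquad y\in A_i^3 .
\end{equation}

\emph{Step 3: the interior.} If $B(x,(10i-4)M)\subset\Lambda$, let $y_0$ be any site of $A_i^2$. Otherwise, by the cone property, choose $y_0\in A_i^2$ with $B(y_0,k)\subset\Lambda^c$; then $P_{y_0}u=0$. The set $A_i^2$ is connected because $d\ge2$. So by \eqref{eq:taylor} the bound \eqref{eq:annulus} also holds for $u-P_{y_0}u$ on $A_i^2$.

Let $\vartheta$ be a cut-off equal to $1$ on $B(x,(10i-5)M)$ and to $0$ outside $B(x,(10i-\frac92)M)$. The field $z=\tilde\vartheta\,(u-P_{y_0}u)$ vanishes outside $B_i\cap\Lambda$, and $\nabla^kz(x)=\nabla^ku(x)$. Subtracting $P_{y_0}u$ does not change the terms $U_y''(u)$, and it increases the sum of the terms $|\partial u(y)|^2$ over $B_i$ by a factor $N^{o(1)}$ at most. So Lemma~\ref{lem:cut}(a) gives
\[
\E\Big[\one_{G_i}\sum_ye_y(z)\Big]\le N^{o(1)}\cE_{B_i}(u)+\ngl .
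\]
We conclude by applying \eqref{eq:gap} to $\mu^i$ and $z$.
\end{proof}

\subsection{The sharp bound on large scales}
Let $\mathsf A$ be the average over cubes of radius $\lfloor R/(2k^2)\rfloor$, and put $S_R=1-(1-\mathsf A^{2k})^k$. The kernel of $S_R$ is supported in $B(0,R)$ and bounded by $CR^{-d}$. Its Fourier multiplier satisfies
\begin{equation}\label{eq:mult}
0\le\hat S_R\le1,\qquad1-\hat S_R(\theta)\le C(R|\theta|)^{2k},\qquad\hat S_R(\theta)\le C(R|\theta|)^{-2k}.
\end{equation}
Consequently $\|(1-S_R)v\|\le CR^k\|\nabla^kv\|$, and $\|\nabla^jS_Rv\|\le CR^{-j}\|v\|$ for $j\le k+1$.

\begin{lemma}\label{lem:sharp}
In {\rm(M0)}, if $u$ is tame and $N^\alpha\le R\le\sqrt N$, then
\[
\E\|\nabla^ku\|^2\le N^{o(1)}\cE(u)+\ngl,\qquad\E\|\nabla^kS_Ru\|^2\le C\cE(u)+\ngl,
\]
with $C$ independent of $\alpha$.
\end{lemma}

\begin{proof}
The first bound is Lemma~\ref{lem:crude} summed over $x$. For the second take $K=4d$, and fix $L$ so large that Lemma~\ref{lem:clusters} applies to the $L$-bad sites with $r=10L$. Let $\mathcal G$ be the set of good sites at distance more than $r_0$ from $\Lambda^c$. Lemma~\ref{lem:local} with $v=\mu_x(u)$ and Fact~\ref{fact}(c) give
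\begin{equation}\label{eq:ongood}
\E\|\one_{\mathcal G}\nabla^ku\|^2\le C\cE(u).
\end{equation}

Let $\cC$ be a component as in Lemma~\ref{lem:clusters}. Its exterior boundary consists of the sites which are $*$-adjacent to $\cC$ and lie in the infinite component of $\Z^d\setminus\cC$. For any finite $*$-connected set this boundary is connected \citep{Tim13}. So its $2k$-neighbourhood $A_\cC$ is a connected set of good sites. Pick $y_\cC\in A_\cC$. Fill $\cC$ by adding the finite components of its complement. The maximal filled sets are disjoint. Let $\hat u=P_{y_\cC}u$ on each of them, and $\hat u=u$ elsewhere.

If $B(x,k)$ meets both a maximal filled set and its complement, then it lies in the corresponding $A_\cC$. So by \eqref{eq:taylor}
\[
|\nabla^k\hat u(x)|\le\one\{x\text{ good}\}|\nabla^ku(x)|+C\sum_{\cC:\,x\in A_\cC}|\cC|^k\sum_{y\in A_\cC}|\nabla^ku(y)| .
\]
It follows that with overwhelming probability $\|u-\hat u\|\le N^{o(1)}\|\nabla^ku\|$ and
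\[
|\nabla^kS_R\hat u(x)|\le CR^{-d}\sum_{y\in B(x,2R)\text{ good}}w_y|\nabla^ku(y)|,
\]
where $w^2$ is admissible by Lemma~\ref{lem:clusters}. The good sites outside $\mathcal G$ at which $\nabla^ku\ne0$ are at bounded distance from the boundary of $ND$, so at most $CR^{d-1}$ of them lie in $B(x,2R)$. The Cauchy--Schwarz inequality now gives, with overwhelming probability,
\[
\|\nabla^kS_Ru\|^2\le2\|\nabla^kS_R\hat u\|^2+CR^{-2k}\|u-\hat u\|^2\le C\|\one_{\mathcal G}\nabla^ku\|^2+N^{o(1)}R^{-1}\|\nabla^ku\|^2 .
\]
Take expectations, and use \eqref{eq:ongood} and the first bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:var}]
Let $\|f\|=1$ and $X=\la f,\vr\ra$, and let $u$ be given by Lemma~\ref{lem:HS}. Up to negligible errors, $\var X$ equals both $\cE(u)$ and $\E\la f,u\ra$. Write $u=S_Ru+(1-S_R)u$ with $R=N^\alpha$. Lemma~\ref{lem:sharp} gives
\[
\E\la f,u\ra\le\big(C\|f\|_*+N^{o(1)}R^k\big)\cE(u)^{1/2}+\ngl .
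\]
Choose $\alpha<\eps/(2k)$. The resulting bound is uniform in $n$, so it holds for the original model.
\end{proof}

\section{Homogenisation}\label{sec:hom}

In this section the exponents $C$ in $\ell^C$ do not depend on $\alpha$, because $N^{o(1)}\le\ell$ for large $N$.

\subsection{A law of large numbers}

\begin{lemma}\label{lem:lln}
Let $F$ be a measurable function of $(\vr,\xi)$ in $B(0,20\ell)$ with $|F|\le1$, unchanged when an element of $\cP$ is added to $\vr$. Let $F_x$ be its translates. If $N^\alpha\le\ell$, $\ell^2\le R\le\sqrt N$ and $B(x_0,4R)\subset\Lambda$, then
\[
\E\Big|\frac1{|B(x_0,R)|}\sum_{x\in B(x_0,R)}F_x-\bar F\Big|^2\le\frac{\ell^C}R ,
\]
where the number $\bar F$ depends on $F$ and $R$, but not on $N$, $D$ or $x_0$.
\end{lemma}

\begin{proof}
Given $\vr$, the $F_x$ are independent at distances larger than $40\ell$. So we may integrate out $\xi$ and assume that $F$ depends only on $\vr$. Let $G$ be the average in the statement.

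We first bound its variance in (M1). Let $u$ be given by Lemma~\ref{lem:HS}. For $x\in B(x_0,R)$ put $z_x=\tilde\vartheta\,(u-P_xu)$, where $\vartheta=1$ on $B(x,21\ell)$ and $\vartheta=0$ outside $B(x,22\ell)$. On $B(x,20\ell)$ the field $u-z_x$ takes values in $\cP$. Hence $\E[F_x\,\partial^*(u-z_x)]=0$, by Fact~\ref{fact}(a) if $F$ is smooth and by mollification in general. Lemmas~\ref{lem:cut}(a) and~\ref{lem:crude} and \eqref{eq:taylor} give $\cQ(z_x)\le\ell^C\cE_{B(x,30\ell)}(u)+\ngl$. Therefore, up to negligible errors,
\[
\var G=\E[G\,\partial^*u]\le CR^{-d}\sum_x\cQ(z_x)^{1/2}\le\ell^CR^{-d/2}\cE(u)^{1/2},\qquad\cE(u)\le\var G .
\]
Thus $\var_tG\le\ell^CR^{-d}$, where the subscript indicates the parameter $t\in[0,N^C]$ of (M1).

The marginal law of the heights in $\Sigma$ is even, and its potential has Hessian at least $2t$ by Pr\'ekopa's theorem. The Poincar\'e inequality of Fact~\ref{fact}(b) then gives $\E_t\|\vr\one_\Sigma\|^2\le C|\Sigma|/t$ and $\var_t\|\vr\one_\Sigma\|^2\le C|\Sigma|/t^2$. Since $|\Sigma|\le CR^{d-1}$,
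\[
\Big|\frac{\mathrm d}{\mathrm dt}\E_tG\Big|=\big|\cov_t(G,\|\vr\one_\Sigma\|^2)\big|\le\frac{\ell^C}{t\sqrt R}.
\]
We integrate from $t=N^{-q}$ to $t=N^q$, with $q$ a large constant. At the lower end the measure is within $1/N$ of (M0) in total variation. At the upper end, outside an event of probability $1/N$, the heights $b=\vr\one_\Sigma$ are at most $\eps\eps_0$, where $\eps=N^{-d-1}$.

It remains to compare the laws in $B(x_0,3R)$ with boundary values $b$ and $0$. For $\vr$ supported in this cube, convexity gives $H((1-\eps)\vr+b)\le H(\vr)+C\eps R^d$. The partition function is even and log-concave in $b$, so it is largest at $b=0$. Hence the law with boundary values $b$ dominates $1-C\eps R^d$ times the law of $(1-\eps)\vr$ under zero boundary values. This holds for $b=0$ too, so the two laws are within $C/N$ in total variation. The lemma follows, with $\bar F$ the mean of $G$ for the model in $B(x_0,3R)$ with zero boundary values.
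\end{proof}

\subsection{Locality of the conditional law}
For the rest of the section we use (M2).

\begin{lemma}\label{lem:mix}
Let $G(\vr,\psi)$ depend on $\vr$ only through the heights in a set $A$, and let $A^+$ be the $\ell$-neighbourhood of $A$.
\begin{enumerate}[label={\rm(\alph*)},leftmargin=*]
\item If $G$ and $v$ are as in Lemma~\ref{lem:HS}, then $v=v'+v''$, where $v'$ vanishes outside $A^+$ and $\cQ(v'')$ is negligible.
\item If $\|G\|_{L^q}\le C_qN^C$ for all $q$ and $B\supset A^+$, then $\nu(G\mid\vr|_{B^c})-\nu G$ is negligible in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $u=\kappa v$ and $r=\lceil\ell^{2/3}\rceil$. Let $E_j$ be the expected sum of $e_x(u)+\tau|u(x)|^2$ over the sites with $\dist(x,A)\ge jr$. Let $\vartheta$ decrease linearly from $1$ to $0$ as $\dist(\cdot,A)$ goes from $(j+\frac13)r$ to $(j+\frac23)r$. The field $z=(1-\tilde\vartheta)u$ vanishes on $A$. So $\cQ(v,z)=\E[\bar G\,\partial^*z]=0$, and $\cQ(u,z)$ is negligible. Since $N^{o(1)}r^{-2}\le\tau$, Lemma~\ref{lem:cut}(a) gives
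\[
\cQ(z)=\cQ(\tilde\vartheta u)-\cQ(u)+\ngl\le C(E_j-E_{j+1})-E_j+\ngl .
\]
Hence $E_{j+1}\le(1-1/C)E_j+\ngl$. For $j=\lfloor\ell^{1/4}\rfloor$ both $E_j$ and $\cQ(z)$ are negligible, and we take $v'=\tilde\vartheta u$.

(b) After a truncation we may assume that $G$ is bounded by $N^C$. Then $\bar G=\partial^*v'+\partial^*v''$. The first term has conditional mean zero, and the second is negligible in $L^2$.
\end{proof}

\subsection{The effective operator}
The Hessian of $-\log p$ at $\psi$ is the symmetric matrix
\[
\cK=\tau-\tau^2\cov(\nu),\qquad\text{so that}\qquad I(N,\ell;h)=\E\la h^N,\cK h^N\ra .
\]
We show that on smooth functions $\cK$ acts like a deterministic operator of order $2k$.

\begin{lemma}\label{lem:flux}
There are an integer $p_0$ and matrices $\mathbf a_\ell$, with $|\mathbf a_\ell|\le\ell^{p_0}$ and not depending on $N$ or $D$, such that the following holds for $N^\alpha\le\ell\le N^{1/(2p_0)}$. Let $h\in C_c^\infty(D)$. Let $g=g(\psi)$ be bounded by $N^C$ and vanish within distance $cN$ of $\Lambda^c$. Then
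\[
\E\big|\la g,\cK h^N\ra-\la\nabla^kg,\mathbf a_\ell\nabla^kh^N\ra\big|\le\frac C\ell\big(\E\|\nabla^kg\|^2\big)^{1/2}+C\ell^{p_0}\big(\E\|\nabla^{k+1}g\|^2\big)^{1/2}+\ngl .
\]
\end{lemma}

\begin{proof}
We write $\approx$ for equality up to an error which is negligible in $L^1$. All sites $x$ below are within distance $\ell$ of the support of $g$.

\emph{Step 1: a local expression.} If $s_x\le\ell/10$, put
\[
r_x(g)=\Pi g(x)-g(x),\qquad\sigma_x(g)=U_x'\cdot\Pi g-\operatorname{div}_{\vr_x}r_x(g)+\tau(\vr_x-\psi_x)\cdot r_x(g).
\]
Otherwise put $r_x(g)=\sigma_x(g)=0$. These quantities are linear in $g$ and depend on $\vr$ and $g$ only in $B(x,\ell)$. Apart from the explicit factor $\vr_x-\psi_x$, they are unchanged when an element of $\cP$ is added to $\vr$. We have $U_x'\cdot\Pi g=U_x'\cdot\zeta$ with $\zeta$ as in \eqref{eq:zeta}, and $|U_x'|\le C$ wherever $\zeta\ne0$. Hence
\[
|r_x(g)|+|\sigma_x(g)|\le\ell^C(1+|\xi_x|)\max_{B(x,\ell)}|\nabla^kg| .
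\]
Almost everywhere on $\{\kappa=1\}$, and therefore up to an error which is negligible in $L^2$,
\begin{equation}\label{eq:ibp}
\partial^*(\kappa\Pi g)=\tau\la\vr-\psi,g\ra+\sum_x\sigma_x(g).
\end{equation}
Take the covariance of \eqref{eq:ibp} with $\tau\la h^N,\vr\ra$ under $\nu$. By Fact~\ref{fact}(a) this gives
\[
\la g,\cK h^N\ra\approx\sum_xb_x(g,h^N),\qquad b_x(g,f)=\tau\cov_\nu\big(\sigma_x(g),\la f,\vr\ra\big)-\tau\,\nu(r_x(g))\cdot f(x).
\]

\emph{Step 2: polynomials do not contribute.} Let $B=B(x,10\ell)$ and $P=P_xh^N$. By Lemma~\ref{lem:mix}(b), $b_x(g,h^N)\approx b_x(g,h^N\one_B)$. Now apply \eqref{eq:ibp} to $P\one_B$ in place of $g$, and take the covariance with $\sigma_x(g)$. The field $\kappa\Pi(P\one_B)$ equals $\kappa P$ on $B(x,\ell)$, so the derivative of $\sigma_x(g)$ along it is $\kappa\tau P(x)\cdot r_x(g)$. The integration by parts is justified by mollification, as in Lemma~\ref{lem:lln}. We get
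\[
b_x(g,P\one_B)\approx-\sum_y\cov_\nu\big(\sigma_x(g),\sigma_y(P\one_B)\big).
\]
Here $\sigma_y(P\one_B)=0$ unless $|y-x|\ge8\ell$. So the right-hand side is negligible by Lemma~\ref{lem:mix}(b), and $b_x(g,h^N)\approx b_x(g,(h^N-P)\one_B)$.

\emph{Step 3: localisation.} Let $b'_x(g,f)$ be the expression $b_x(g,(f-P_xf)\one_B)$ with $\nu$ conditioned further on the heights outside $B(x,12\ell)$. Apply Lemma~\ref{lem:mix}(b) to $r_x(g)$, $\sigma_x(g)$, $\vr_y-\psi_y$ and $\sigma_x(g)(\vr_y-\psi_y)$ for $y\in B$. This gives $b_x(g,h^N)\approx b_x'(g,h^N)$.

The bilinear form $b_x'$ is the translate by $x$ of a function of $(\vr,\xi)$ in $B(0,20\ell)$. This function does not depend on $N$ or $D$, and it is unchanged when an element of $\cP$ is added to $\vr$. The best constant $M_x$ in
\[
|b'_x(g,f)|\le M_x\max_B|\nabla^kg|\,\max_B|\nabla^kf|
\]
satisfies $\|M_x\|_{L^q}\le C_q\ell^C$ for every $q$. At a negligible cost we set $b_x'=0$ when $M_x>\ell^{C+1}$. Define the matrix $\mathbf a(x)$ by $b_x'(G,F)=\nabla^kG\cdot\mathbf a(x)\nabla^kF$ for polynomials $G,F$ of degree at most $k$. Replacing $g$ and $h^N$ by their Taylor polynomials of degree $k$ at $x$ gives
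\[
\la g,\cK h^N\ra\approx\sum_x\nabla^kg(x)\cdot\mathbf a(x)\nabla^kh^N(x)+O(\ell^C\mathcal R),\qquad\mathcal R=\|\nabla^{k+1}g\|+N^{-1}\|\nabla^kg\| .
\]

\emph{Step 4: averaging.} Let $R$ be a large fixed power of $\ell$, and tile $\Z^d$ by cubes of radius $R$. By Lemma~\ref{lem:lln}, on each tile meeting the support of $\nabla^kh^N$ the average of $\mathbf a(x)$ is within $1/\ell$ in $L^2$ of a deterministic matrix $\mathbf a_\ell$. Replace $\nabla^kg$ and $\nabla^kh^N$ by their averages over tiles, which costs $\ell^CR\,\mathcal R$. Then replace $\mathbf a(x)$ by $\mathbf a_\ell$. Since $\|\nabla^kh^N\|\le C$, by the Cauchy--Schwarz inequality this costs $C\ell^{-1}(\E\|\nabla^kg\|^2)^{1/2}$ in $L^1$. Finally undo the averaging, and choose $p_0$ with $\ell^{p_0}\ge\ell^CR$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:hom}}

\subsubsection{Convergence of the Fisher information}
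In this paragraph $I$ refers to the original model and $I_n$ to the regularised one. The matrices $\mathbf a_\ell$ depend on $n$. Lemma~\ref{lem:flux} with $g=(h')^N$ gives, uniformly in $n$,
\begin{equation}\label{eq:fisher}
\E\la(h')^N,\cK h^N\ra=\int\nabla^kh'\cdot\mathbf a_\ell\nabla^kh+O(1/\ell),\qquad\ell^{2p_0}\le N\le\ell^{1/\alpha}.
\end{equation}
The score is $Y=\sqrt\tau\,\E[\la h^N,\xi\ra\mid\psi]$, so convergence in total variation implies $I_n\to I$ for fixed $N$ and $\ell$. Therefore $I(N,\ell;h)$ varies by $O(1/\ell)$ as $N$ runs over the range in \eqref{eq:fisher}.

Adding independent noise decreases the Fisher information, so $I$ is nonincreasing in $\ell$. Put $i(\ell)=I(\ell^{2p_0},\ell;h)$. For $\ell\le\ell'\le\ell^2$ we get
\[
i(\ell')\le I\big((\ell')^{2p_0},\ell;h\big)\le i(\ell)+C/\ell .
\]
By iteration, $i(\ell')\le i(\ell)+2C/\ell$ for all $\ell'\ge\ell$. Hence $i(\ell)$ has a finite limit $\bar a(h,h)$, and $I(N,\ell;h)$ tends to the same limit throughout the range in \eqref{eq:fisher}. We define $\bar a(h',h)$ by polarisation.

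Forms make up a finite-dimensional space, and each of them is determined by its values on finitely many pairs of test functions in $D$. So by \eqref{eq:fisher}, $\bar a$ is a form. It is the limit of the forms with matrices $\mathbf a_\ell$ as first $n\to\infty$ and then $\ell\to\infty$. In particular it does not depend on $D$. This proves the first assertion, with $\alpha_0=1/(2p_0)$.

We now let $n=n(N)$ grow so fast that the covariance matrices of the two models differ by at most $1/N$ in norm. We also require that $|I_n-I|\le1/N$ for all $\ell\le N$, for $h$ and for the finitely many test functions above and their sums. Put $f=\cL h$. Then, for $N^\alpha\le\ell\le N^{1/(2p_0)}$,
\begin{equation}\label{eq:consistency}
I_n(N,\ell;h)\to\bar a(h,h),\qquad\big\|(\nabla^k)^*\mathbf a_\ell\nabla^kh^N-f_N\big\|=o(N^{-k}).
\end{equation}
It remains to bound the variance of $X=\la f_N,\vr\ra$ in the regularised model.

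\subsubsection{Choice of a scale}
Let $u$ be the tame field of Lemma~\ref{lem:HS} for $X$ in (M0). By Proposition~\ref{prop:var} we have $\cE(u)\le C$, and
\begin{equation}\label{eq:variational}
\var X=2\,\E\la f_N,u\ra-\cE(u)+o(1).
\end{equation}
Fix a large integer $M$. The constants $C$ below do not depend on $M$. Define scales by
\[
R_0=\lceil N^\alpha\rceil,\qquad R_1=R_0^2,\qquad\ell_j=R_j^{2k+1},\qquad R_{j+1}=\ell_j^{\,p_0+1}\quad(1\le j\le M),
\]
with $\alpha$ so small that $R_{M+1}\le N^{1/(2p_0)}$. Take a function in $C_c^\infty(D)$ with values in $[0,1]$ which equals $1$ near the support of $h$, and let $\chi(x)$ be its value at $x/N$. Put
\[
u_j=\chi S_{R_j}(\chi u),\qquad1\le j\le M+1 .
\]
By the Poincar\'e inequality, $\|\nabla^i(\chi v)\|\le C\|\nabla^iv\|$ for $v$ supported in $B(0,CN)$. So by Lemma~\ref{lem:sharp}, the two terms in $\chi u=\chi S_{R_0}u+\chi(1-S_{R_0})u$ satisfy
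\[
\E\|\nabla^k(\chi S_{R_0}u)\|^2\le C,\qquad\E\|\chi(1-S_{R_0})u\|^2\le N^{o(1)}R_0^{2k}.
\]
Together with \eqref{eq:mult} and the first bound of Lemma~\ref{lem:sharp}, this gives
\begin{equation}\label{eq:uj}
\E\|\nabla^ku_j\|^2\le C,\qquad\E\|\nabla^{k+1}u_j\|^2\le CR_j^{-2},\qquad\E\|\chi^2u-u_j\|^2\le N^{o(1)}R_j^{2k}.
\end{equation}
Moreover $\E\|\partial\nabla^ku_j\|^2\le CR_j^{-2k}$, because $\E\|\partial u\|^2\le C$.

By \eqref{eq:mult} we have $\sum_j|\hat S_{R_j}-\hat S_{R_{j+1}}|^2\le C$. So there is $j\le M$ such that $\hat u=u_j-u_{j+1}$ satisfies
\[
\E\|\nabla^k\hat u\|^2+\E\|\partial\hat u\|^2\le C/M+o(1).
\]
For an admissible weight $w$, the Poincar\'e inequality on cubes of side $R_0$ gives
\[
\E\sum_yw_y|\nabla^k\hat u(y)|^2\le C\,\E\|\nabla^k\hat u\|^2+N^{o(1)}R_0^2\,\E\|\nabla^{k+1}\hat u\|^2+o(1)\le C/M+o(1).
\]
From now on we use (M2) with $\ell=\ell_j$. By Lemma~\ref{lem:cut}(b),
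\begin{equation}\label{eq:middle}
\cE(\kappa\Pi\hat u)+\E\|\kappa\Pi\hat u-\hat u\|^2\le C/M+o(1).
\end{equation}

\subsubsection{Freezing the low frequencies}
Let
\[
g=\nu(u_{j+1}),\qquad z=g-u_{j+1},\qquad u'=u+\kappa\Pi z .
\]
By Fact~\ref{fact}(b),
\[
\E\|\nabla^kz\|^2\le\ell\,\E\|\partial\nabla^kz\|^2\le C\ell R_{j+1}^{-2k},
\]
which is at most a negative power of $N$. So all the quantities estimated in Lemma~\ref{lem:cut}(b) are $o(1)$ for this $z$. In particular, up to an error which is $o(1)$ in $L^2$,
\[
\partial u'=(1-\kappa\chi S_{R_{j+1}}\chi)\,\partial u .
\]
The operator in brackets is a contraction by \eqref{eq:mult}. Since also $\E H''(\kappa\Pi z)=o(1)$, we obtain
\begin{equation}\label{eq:frozen}
\cE(u')\le\cE(u)+o(1).
\end{equation}

\subsubsection{Conclusion}
Let $v$ be the gradient field of Lemma~\ref{lem:HS} for $G=\tau\la h^N,\vr\ra$ in (M2). By Fact~\ref{fact}(a), every vector field $\zeta$ satisfies
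\[
\Theta(\zeta):=\cE(\zeta,v)=\tau\,\E\la\zeta,h^N-v\ra .
\]
Also $\nu(v)=\tau\cov(\nu)h^N$, so $\Theta(\zeta)=\E\la\zeta,\cK h^N\ra$ when $\zeta$ depends only on $\psi$. Subtracting the identities for $\zeta=h^N$ and $\zeta=v$, and using \eqref{eq:consistency}, we find
\[
\cE(v)+\tau\E\|v-h^N\|^2=I_n(N,\ell;h)=\bar a(h,h)+o(1).
\]
Consequently $\Theta(\zeta)^2\le C\min(\cE(\zeta),\tau\E\|\zeta\|^2)$. We evaluate $\Theta$ on the decomposition
\[
u'=g+(1-\chi^2)u+(\chi^2u-u_j)+\hat u+(\kappa\Pi z-z).
\]
The second term vanishes within distance $cN$ of the support of $h^N$, so its contribution is negligible by Lemma~\ref{lem:mix}(a). The third contributes $o(1)$ by \eqref{eq:uj}, since $\tau R_j^{2k}=1/R_j$. The fourth contributes $O(M^{-1/2})+o(1)$ by \eqref{eq:middle}. The fifth is $o(1)$ in $L^2$.

For the first term, note that by Jensen's inequality $g$ satisfies the first two bounds in \eqref{eq:uj} with index $j+1$. In particular $\E\|g\|^2\le CN^{2k}$. Lemma~\ref{lem:flux} and \eqref{eq:consistency} give
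\[
\Theta(g)=\E\la g,f_N\ra+o(1)=\E\la u_{j+1},f_N\ra+o(1)=\E\la u,f_N\ra+o(1).
\]
In the last step we used $\chi f_N=f_N$ and the third bound in \eqref{eq:uj}. Finally, $\cE(u'-v)\ge0$ and \eqref{eq:frozen} yield
\[
\cE(u)\ge2\Theta(u')-\cE(v)-o(1)\ge2\,\E\la f_N,u\ra-\bar a(h,h)-CM^{-1/2}-o(1).
\]
By \eqref{eq:variational}, $\limsup\var X\le\bar a(h,h)+CM^{-1/2}$. We let $M\to\infty$.\qed

\appendix
\section{Local coercivity}\label{app}

Here we prove Lemma~\ref{lem:local}. We first show that the configuration can be flattened around a good site. We then show that from a flat configuration one can reach the curvature of $V$.

\subsection{Flattening}

\begin{lemma}\label{lem:flat}
If $x$ is $L$-good, there is a configuration $\vr^*$ which equals $\vr$ outside $B(x,L)\cap\Lambda$, equals an element of $\cP$ on $B(x,L^{1/8})$, and satisfies $U_y((1+L^{-K}/4)\vr^*)\le\lambda$ for all $y\in B(x,2L)$.
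\end{lemma}

\begin{proof}
By \eqref{eq:good}, $|\nabla^k\vr|\le C\lambda$ on $B(x,4L)$. If $B(x,L)\subset\Lambda$, we subtract $P_x\vr$ from $\vr$ and add it back at the end. Otherwise, by the cone property, $\vr$ vanishes on a cube of radius $k$ in $B(x,2L)$. In both cases \eqref{eq:taylor} gives $|\nabla^j\vr|\le C\lambda L^{k-j}$ on $B(x,4L)$.

Choose $y_1$ with $|y_1|\le C\lambda$ and $B(y_1,\lambda)$ contained in the cone $\Gamma$, and put $\hat\vr=\bar\vr(\cdot+y_1)$. If $B(x,L)$ meets $\Lambda^c$, then $\hat\vr$ vanishes on $B(x,3L)\setminus\Lambda$. On $B(x,3L)$ we have $U_y((1+\delta_1)\hat\vr)\le1/\delta_1$, and $|\nabla^j(\hat\vr-\vr)|\le C\lambda^2L^{k-j-1}$ for $j<k$.

Let $\vartheta_0$ be a smooth cut-off on scale $L$, equal to $1$ on $B(x,L/2)$ and to $0$ outside $B(x,L)$. Put $\vartheta=\vartheta_0^q$ with $q=k+4kK$, and $\vr^1=\vr+\vartheta(\hat\vr-\vr)$. Near a site $y$ we have $\vr^1=(1-\vartheta(y))\vr+\vartheta(y)\hat\vr+e$, where by the product rule
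\[
[e]_y\le C\lambda^2L^{-1}\big(\vartheta_0(y)+L^{-1}\big)^{q-k}\le CL^{-1/4}\big(\vartheta(y)+L^{-K}\big).
\]
For the last inequality, distinguish whether or not $\vartheta_0(y)\ge L^{-1/(4k)}$. For large $L$ it follows that
\[
\frac{1-\vartheta(y)}{1+L^{-K}}+\frac{\vartheta(y)}{1+\delta_1}+\frac{[e]_y}{\eps_0}\le\frac1{1+L^{-K}/4}.
\]
So $\vr^1$ satisfies the required energy bound by \eqref{eq:conv}.

On $B(x,L/2)$ we have $\vr^1=\hat\vr$ and $|\nabla^k\hat\vr|\le C$. If $\dist(x,\Lambda^c)>L^{1/4}$, let $t=L^{1/8}$ and $P=P_x\hat\vr$. Otherwise let $t=L^{1/4}$ and $P=0$. In both cases $|\nabla^j(\hat\vr-P)(y)|\le C(t+|y-x|)^{k-j}$. Let $\vartheta_1$ be a logarithmic cut-off, equal to $0$ on $B(x,t)$ and to $1$ outside $B(x,t^2)$, with
\[
|\nabla^j\vartheta_1(y)|\le\frac C{(t+|y-x|)^j\log t},\qquad1\le j\le k .
\]
Put $\vr^*=P+\vartheta_1(\vr^1-P)$. Each window which has changed equals that of $\vartheta_1(y)\hat\vr$ up to an error $O(1/\log L)$. We conclude by \eqref{eq:conv}, since $\delta_1$ does not depend on $L$.
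\end{proof}

\subsection{Directions of zero energy}
In this subsection $V,W,U$ are the original potentials and the index $n$ is displayed. We write $\dom\Phi=\{\Phi<\infty\}$. A vector $\bar z$ is \emph{null for $\Phi$ on $\cO$} if the distributional derivative of $\mathrm e^{-\Phi}$ along $\bar z$ is a constant multiple of $\mathrm e^{-\Phi}$ on $\cO$. Null vectors form a linear space.

\begin{lemma}\label{lem:null}
Let $\Phi_n\ge0$ be smooth convex functions converging pointwise to $\Phi$. Let $\cO$ be an open convex set meeting the interior of $\dom\Phi$. If
\[
\int_\cO\big(|z_n-\bar z|^2+|\partial z_n|^2+\Phi_n''(z_n)\big)\,\mathrm e^{-\Phi_n}\to0
\]
for some vector fields $z_n$, then $\bar z$ is null for $\Phi$ on $\cO$.
\end{lemma}

\begin{proof}
Let $\zeta,\zeta_1\in C_c^\infty(\cO)$ with $\zeta_1=1$ on the support of $\zeta$. Integrating by parts as in Fact~\ref{fact}(a),
\[
\Big|\int\bar z\cdot\partial\zeta\;\mathrm e^{-\Phi}\Big|=\lim_n\Big|\int\zeta\,\partial^*(\zeta_1z_n)\,\mathrm e^{-\Phi_n}\Big|\le C(\zeta_1)\Big(\int\zeta^2\mathrm e^{-\Phi}\Big)^{1/2}.
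\]
So the derivative of $\mathrm e^{-\Phi}$ along $\bar z$ is a function, and it vanishes outside $\dom\Phi$.

Now let $\zeta$ be supported in the interior of $\dom\Phi$. On its support $\Phi_n$ and $\Phi_n'$ are bounded, $\Phi_n'\to\Phi'$ almost everywhere, and $\Phi_n''$ is bounded in $L^1$. By the Cauchy--Schwarz inequality the vector $\int\zeta\,\Phi_n''z_n$ tends to zero. It equals $-\int\Phi_n'\operatorname{div}(\zeta z_n)$, which tends to $-\int\Phi'\,\bar z\cdot\partial\zeta$. Hence $\bar z\cdot\Phi'$ is constant on the interior of $\cO\cap\dom\Phi$.
\end{proof}

Let $\iota$ be a linear right inverse of $a\mapsto\nabla^ka(x)$ whose values are supported in $B(x,k)$. Call an open ball $\cO$ with centre $p_*$ \emph{reachable} if there is a finitely supported configuration $a$ with $\nabla^ka(x)=p_*$ and the following property. Every term of $H$ other than the $V$-term at $x$ is finite in a neighbourhood of $a+\iota(p-p_*)$, for all $p\in\overline\cO$.

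\begin{lemma}\label{lem:bulk}
There are finitely many reachable balls $\cO_j$ such that, for $n\ge n_0$, all vectors $\bar p$ and all vector fields $F_j$ on $\cO_j$,
\[
|\bar p|^2\le C\sum_j\int_{\cO_j}\big(|F_j-\bar p|^2+|\partial F_j|^2+V_n''(F_j)\big)\,\mathrm e^{-V_n}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the set of $p$ such that $W$ is finite near the polynomials $P$ with $\nabla^kP=p$. It is open, convex and symmetric. By (V) and (W) it contains the compact set $\{V=0\}$. Let $\mathcal S$ consist of the points of $\mathcal U$ which are interior points of $\dom V$, or boundary points with a unique supporting hyperplane.

We claim that every $p\in\mathcal S$ is the centre of a reachable ball. Suppose that $p$ is a boundary point, with outer normal $\mathbf n$. Let $\mathsf B=\mathbf n\cdot\nabla^k$ and $b=\mathsf B^*\one_x$. The function $\mathsf Bb(y)=\la\mathsf B^*\one_x,\mathsf B^*\one_y\ra$ has a strict maximum at $x$. Let $P$ be a polynomial with $\nabla^kP=p-\eps\nabla^kb(x)$. Then $\nabla^k(P+\eps b)$ equals $p$ at $x$. At the other sites it takes finitely many values $p+\eps p'$, each with $\mathbf n\cdot p'<0$. For small $\eps$ these are interior points of $\dom V$, and all the $W$-terms are finite near $P+\eps b$. If $p$ is an interior point we simply take $b=0$. Now multiply $P$ by a logarithmic cut-off equal to $1$ on $B(x,t)$ and to $0$ outside $B(x,t^2)$. The new windows are within $C/\log t$ of those of $sP$ with $s\in[0,1]$. For large $t$ this proves the claim.

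Suppose that $\bar p\ne0$ is null for $V$ on all these balls. Then $\bar p\cdot V'$ is constant on the interior of $\mathcal U\cap\dom V$, and the constant is zero because $V$ is even. So the derivative of $\mathrm e^{-V}$ along $\bar p$ vanishes on every ball. The boundary points of a convex set with more than one supporting hyperplane have surface measure zero, so almost every line parallel to $\bar p$ avoids them. Hence $\mathrm e^{-V}$ is essentially constant on almost every such line in $\mathcal U$. It follows that $V(t\bar p)=0$ whenever $t\bar p\in\mathcal U$. This is impossible, because $\mathcal U$ is an open neighbourhood of the compact set $\{V=0\}$.

So finitely many of the balls already have no common null vector other than $0$. If the inequality failed for these balls along a sequence $n\to\infty$, $C\to\infty$, with $|\bar p|=1$, Lemma~\ref{lem:null} would produce such a vector.
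\end{proof}

Let $r_0\ge\rho$ be such that the configurations $a$ attached to the balls $\cO_j$ are supported in $B(x,r_0)$. Closer to $\Lambda^c$ they are not available, and we use the following substitute. For a given $r$ let $B'=B(x,4r)$, let $\Phi=\sum_{y\in B(x,r)}U_y$, and define $\Phi_n$ accordingly. Let $\cO$ be the set of configurations $a$ supported in $B'\cap\Lambda$ with $[a]_y<\eps_0/2$ for all $y\notin B(x,r)$. For $s\le r$ let $\vartheta_s$ be a smooth cut-off on scale $s$, equal to $1$ on $B(x,2s)$ and to $0$ outside $B(x,3s)$.

\begin{lemma}\label{lem:boundary}
There is a constant $r$ such that the following holds if $\dist(x,\Lambda^c)\le r_0$ and $n\ge n_0$. For all $v\in(\R^m)^\Lambda$ and all vector fields $z$ on $\cO$,
\[
|\nabla^kv(x)|^2\le C\int_\cO\big(|z-\vartheta_rv|^2+|\partial z|^2+\Phi_n''(z)\big)\,\mathrm e^{-\Phi_n}+\tfrac12\max_{B'}|\nabla^kv|^2 .
\]
\end{lemma}

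\begin{proof}
By the cone property there is a constant $s_0\ge r_0$ such that $B(x,s_0)\setminus\Lambda$ contains a cube of radius $k$. Let $s_j=10^js_0$ and $r=s_J$, with $J$ to be chosen. By \eqref{eq:taylor}, if $\max_{B'}|\nabla^kv|=1$, then $[\vartheta_{s_j}v]_y\le C_1$ for all $y$ and all $j\le J$, with $C_1$ independent of $J$. Put $t=\eps_0/(4C_1)$.

Suppose that the inequality fails along a sequence $n\to\infty$, $C\to\infty$. We normalise $\max_{B'}|\nabla^kv|=1$. Along a subsequence the shape of $B'\cap\Lambda$ is fixed and $v$ converges near $B'$ to some $\bar v$ with $|\nabla^k\bar v(x)|^2\ge1/2$. By Lemma~\ref{lem:null}, $\bar z=\vartheta_r\bar v$ is null for $\Phi$ on $\cO$. The constant in the definition of a null vector is zero, as $\Phi$ is even. So inside $\cO$, translations along $\bar z$ preserve the interior of $\dom\Phi$ and the value of $\Phi$ there.

Let $a_0=0$ and $a_{j+1}=a_j+t\vartheta_{s_{j+1}}\bar v$. We show by induction that $a_j$ is an interior point of $\dom\Phi$ and that $V(\nabla^ka_j(x))=0$. Let $j<J$. The segment $a_j+[-t,t]\bar z$ lies in $\cO$. Hence it lies in the interior of $\dom\Phi$, and $\Phi$ is constant on it. Each convex term of $\Phi$ is therefore affine on the segment. The $V$-term at $x$ is nonnegative and vanishes at the midpoint, so it vanishes on the whole segment. The windows of $a_{j+1}$ at the sites of $B(x,s_{j+1})$ are those of $a_j+t\bar z$. Its other windows are those of $t\vartheta_{s_{j+1}}\bar v$, which have norm at most $\eps_0/4$. This completes the induction.

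We obtain $V(Jt\,\nabla^k\bar v(x))=0$, which contradicts (V) if $J$ is large.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:local}}
We return to the regularised potentials and put $r_1=4r$. Let $\mathcal F_x$ be the event that there is a configuration $\vr^*$ with the properties listed in Lemma~\ref{lem:flat}. It is determined by the heights outside $B(x,L)$. The law $\mu_x$ has density proportional to $\exp(-H_x)$, where $H_x=\sum_{y\in B(x,2L)}U_y$.

On $\mathcal F_x$, \eqref{eq:conv} gives $U_y(\vr^*+b)\le\lambda$ whenever $\max|b|\le cL^{-K}$. By (V) and \eqref{eq:taylor}, $H_x(\vr)\ge cL^{-k}\max|\vr-\vr^*|-C\lambda L^d$. So for large $L$,
\[
\mathrm e^{-L^{d+1}}\le\int\mathrm e^{-H_x}\le\int(1+\|\vr-\vr^*\|^2)\,\mathrm e^{-H_x}\le\mathrm e^{L^{d+1}}.
\]
This proves the bound on $\tr\cov(\mu_x)$.

Let $\dist(x,\Lambda^c)>r_0$. For each ball $\cO_j$ of Lemma~\ref{lem:bulk}, with centre $p_j$ and configuration $a_j$, consider
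\[
\vr=\vr^*+a_j+\iota(p-p_j)+b,\qquad p\in\cO_j .
\]
Here $b$ is supported in $B(x,L)\cap\Lambda$ and satisfies $\nabla^kb(x)=0$ and $\max|b|\le cL^{-K}$. The set of such $b$ has volume at least $\exp(-L^{d+1})$. Since $\vr^*$ is an element of $\cP$ near $x$, we have $\nabla^k\vr(x)=p$, and all other terms of $H_x$ are at most $\lambda$. So on these configurations the density of $\mu_x$ is at least $\exp(-2L^{d+1}-V(p))$. Apply Lemma~\ref{lem:bulk} with $\bar p=\nabla^kv(x)$ and $F_j(p)=\nabla^ku(x)$, and integrate over $b$. This gives \eqref{eq:local}.

Let $\dist(x,\Lambda^c)\le r_0$. Consider $\vr=\vr^*+a+b$, where $a\in\cO$ and $b$ is supported in $(B(x,L)\setminus B')\cap\Lambda$ with $\max|b|\le cL^{-K}$. On these configurations the density of $\mu_x$ is at least $\exp(-2L^{d+1}-\Phi_n(a))$. Apply Lemma~\ref{lem:boundary} with $z=\vartheta_ru$. Since $u-v$ vanishes on a cube of radius $k$ in $B'$, \eqref{eq:taylor} gives $|z-\vartheta_rv|\le C\max_{B'}|\nabla^k(u-v)|$. Integrating over $b$ gives \eqref{eq:local}.\qed

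\begin{thebibliography}{99}
\bibitem[Adams et~al.(2019)]{ABKM19} S.~Adams, S.~Buchholz, R.~Koteck\'y and S.~M\"uller. Cauchy--Born rule from microscopic models with non-convex potentials. arXiv:1910.13564, 2019.
\bibitem[Anderson(1955)]{And55} T.~W. Anderson. The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. \emph{Proc. Amer. Math. Soc.} 6, 1955.
\bibitem[Armstrong et~al.(2019)]{AKM19} S.~Armstrong, T.~Kuusi and J.-C. Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.
\bibitem[Armstrong and Wu(2023)]{AW23} S.~Armstrong and W.~Wu. The scaling limit of the continuous solid-on-solid model. Preprint, 2023.
\bibitem[Bakry et~al.(2014)]{BGL14} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem[Bauerschmidt et~al.(2024)]{BBD24} R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. Stochastic dynamics and the Polchinski equation: an introduction. \emph{Probab. Surv.} 21, 2024.
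\bibitem[Biskup and Spohn(2011)]{BS11} M.~Biskup and H.~Spohn. Scaling limit for a class of gradient fields with nonconvex potentials. \emph{Ann. Probab.} 39, 2011.
\bibitem[Bobkov(1999)]{Bob99} S.~G. Bobkov. Isoperimetric and analytic inequalities for log-concave probability measures. \emph{Ann. Probab.} 27, 1999.
\bibitem[Buchholz et~al.(2026)]{BCS26} S.~Buchholz, C.~Cotar and F.~Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field. arXiv:2608.14526, 2026.
\bibitem[Caravenna and Deuschel(2009)]{CD09} F.~Caravenna and J.-D. Deuschel. Scaling limits of $(1+1)$-dimensional pinning models with Laplacian interaction. \emph{Ann. Probab.} 37, 2009.
\bibitem[Cipriani et~al.(2019)]{CDH19} A.~Cipriani, B.~Dan and R.~S. Hazra. The scaling limit of the membrane model. \emph{Ann. Probab.} 47, 2019. arXiv:1801.05663.
\bibitem[Cipriani et~al.(2021)]{CDH21} A.~Cipriani, B.~Dan and R.~S. Hazra. The scaling limit of the $(\nabla+\Delta)$-model. \emph{J. Stat. Phys.} 182, 2021.
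\bibitem[Dario(2023)]{Dar23} P.~Dario. Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models. arXiv:2302.00547, 2023.
\bibitem[Eldan(2013)]{Eld13} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.
\bibitem[Giacomin et~al.(2001)]{GOS01} G.~Giacomin, S.~Olla and H.~Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.} 29, 2001.
\bibitem[Helffer and Sj\"ostrand(1994)]{HS94} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74, 1994.
\bibitem[Kannan et~al.(1995)]{KLS95} R.~Kannan, L.~Lov\'asz and M.~Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.} 13, 1995.
\bibitem[Magazinov and Peled(2022)]{MP22} A.~Magazinov and R.~Peled. Concentration inequalities for log-concave distributions with applications to random surface fluctuations. \emph{Ann. Probab.} 50, 2022.
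\bibitem[Miller(2011)]{Mil11} J.~Miller. Fluctuations for the Ginzburg--Landau $\nabla\phi$ interface model on a bounded domain. \emph{Comm. Math. Phys.} 308, 2011.
\bibitem[Mi{\l}o\'s and Peled(2015)]{MiP15} P.~Mi{\l}o\'s and R.~Peled. Delocalization of two-dimensional random surfaces with hard-core constraints. \emph{Comm. Math. Phys.} 340, 2015.
\bibitem[Naddaf and Spencer(1997)]{NS97} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183, 1997.
\bibitem[OpenAI(2026)]{OAI26} OpenAI. Uniform real Lipschitz surfaces on the triangular lattice. Preprint, github.com/openai/math, 2026.
\bibitem[Richthammer(2007)]{Ric07} T.~Richthammer. Translation-invariance of two-dimensional Gibbsian point processes. \emph{Comm. Math. Phys.} 274, 2007.
\bibitem[Ruelle(1976)]{Rue76} D.~Ruelle. Probability estimates for continuous spin systems. \emph{Comm. Math. Phys.} 50, 1976.
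\bibitem[Schweiger(2020)]{Sch20} F.~Schweiger. The maximum of the four-dimensional membrane model. \emph{Ann. Probab.} 48, 2020.
\bibitem[Thoma(2023)]{Tho23} E.~Thoma. Thermodynamic and scaling limits of the non-Gaussian membrane model. \emph{Ann. Probab.} 51, 2023.
\bibitem[Tim\'ar(2013)]{Tim13} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141, 2013.
\end{thebibliography}

\end{document}
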